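# The topology of four-manifolds with half positive isotropic curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed oriented four-manifold with half positive isotropic curvature. We prove that $\pi_1(M)$ is virtually free and that, up to orientation, a finite cover of $M$ is homotopy equivalent and topologically $s$-cobordant to a connected sum of copies of $S^1\times S^3$ and $\overline{\mathbb{CP}}^2$. All these connected sums occur. We also decompose $M$ itself up to homotopy. The results apply in particular to anti-self-dual manifolds of positive scalar curvature. The main analytic step works in every dimension: positivity of the Weitzenböck operator on two-forms forces the fundamental group to be virtually free.

## 1. Introduction

Manifolds are smooth and connected. An oriented Riemannian four-manifold has *half positive isotropic curvature* (half PIC) if one of the diagonal blocks $\frac{R}{12}+W^\pm$ of its curvature operator is 2-positive. We orient the manifold so that this is the self-dual block. The condition then reads
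$$\tfrac R3-2W^+>0\quad\text{on }\Lambda^+. \tag{1}$$

Ricci flow preserves half PIC. Moreover, every Ricci flow invariant curvature cone in dimension four that is strictly smaller than $\{R\ge0\}$ lies in the closure of one of the two half PIC cones [RS]. Hamilton posed the problem of understanding the singularities of these flows, and through them the topology of closed half PIC manifolds. Cao and Xie [CX] describe their work on half PIC solitons as a first step towards this problem; see also [RS]. We address the topological question directly.

### Previous results

When both blocks are 2-positive (PIC), Hamilton [Ha], Chen–Zhu [CZ] and Chen–Tang–Zhu [CTZ] obtained a diffeomorphism classification. The closed oriented examples are $S^4$ and connected sums of quotients of $S^3\times\mathbb R$.

For half PIC, Richard and Seshadri [RS] showed that $b^+=0$, that the condition is preserved by connected sums, and that the Einstein examples are $S^4$ and $\overline{\mathbb{CP}}^2$. By the theorems of Donaldson and Freedman, $b^+=0$ settles the simply connected case up to homeomorphism, as LeBrun [Le] had observed for anti-self-dual metrics with $R>0$. For those metrics, Reznikov [Re] showed that $\pi_1$ surjects onto $\mathbb Z$ if it has a nontrivial finite-dimensional unitary representation. I know of no earlier structure theorem for $\pi_1$, even in the anti-self-dual case.

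### New results

Put
$$X_{m,k}=\#m\,(S^1\times S^3)\ \#\ k\,\overline{\mathbb{CP}}^2,\qquad X_{0,0}=S^4.$$
By a *homotopy space form* we mean an oriented three-dimensional Poincaré complex, in the sense of [Wa], with finite fundamental group. Its universal cover is homotopy equivalent to $S^3$.

**Theorem A.** *Let $M$ be a closed oriented four-manifold with a metric satisfying (1). Let $m=b_1(M)$ and $k=b_2(M)$.*

1. *There are finite groups $G_i$, possibly trivial, of cohomological period dividing $4$, such that*
$$\pi_1(M)\cong (G_1\rtimes\mathbb Z)*\cdots*(G_m\rtimes\mathbb Z).$$
*In particular $\pi_1(M)$ is virtually free, and it is trivial if $b_1(M)=0$.*

2. *There is an orientation-preserving homotopy equivalence*
$$M\simeq N_1\#\cdots\#N_m\ \#\ k\,\overline{\mathbb{CP}}^2,$$
*where $N_i$ is the mapping torus of an orientation-preserving self-equivalence of a homotopy space form with fundamental group $G_i$.*

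3. *If $\pi_1(M)$ is torsion-free, as it is after passing to a finite cover, then $M$ is homotopy equivalent and topologically $s$-cobordant to $X_{m,k}$. If also $m\le1$, then $M$ is homeomorphic to $X_{m,k}$.*

Every $X_{m,k}$ has a metric satisfying (1), by the connected sum theorem of [RS]. So part 3 is the exact list of homotopy types with torsion-free fundamental group.

The theorem has a conformally invariant consequence. Write $Y[g]$ for the Yamabe constant, and $|W^+|^2$ for the sum of the squares of the eigenvalues of $W^+$.

**Corollary.** *The conclusions of Theorem A hold for every closed oriented $(M^4,g)$ with $Y[g]>2\sqrt6\,\|W^+\|_{L^2}$. In particular they hold for every closed anti-self-dual manifold of positive scalar curvature.*

The constant is sharp, since the Einstein product metric on $S^2\times S^2$ gives equality.

The main geometric step is the following theorem. Write the Hodge Laplacian on two-forms as $\Delta=\nabla^*\nabla+\mathcal R$. In dimension four, $\mathcal R=\frac R3-2W^+$ on $\Lambda^+$.

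**Theorem B.** *Let $M^n$ be a closed Riemannian manifold. Suppose that either*

*(i) $\mathcal R>0$ on $\Lambda^2$, or*

*(ii) $n=4$, $M$ is oriented, and $\mathcal R>0$ on $\Lambda^+$.*

*Then $\pi_1(M)$ is virtually free.*

In even dimensions PIC implies (i) [MW]. So Theorem B also gives a short proof, in all even dimensions, of Gromov's conjecture [Gr] that closed PIC manifolds have virtually free fundamental group. For PIC in dimensions $n\ge5$, Ricci flow gives a classification when there are no incompressible space forms [Br, BT]. Huang [Hu] has proposed an extension removing that hypothesis, and Chow–Wang [CW] treat $n=5,6$. Those arguments require PIC itself.

**What is not proved.** We do not obtain a diffeomorphism classification, nor a homeomorphism when $m\ge2$. When $G_i\neq1$, we do not show that $N_i$ can be taken to be an isometric quotient of $S^3\times\mathbb R$. Ricci flow is not used, and the soliton classification sought in [CX] is not addressed.

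**Method.** Positivity of $\mathcal R$ lets us replace a compactly supported one-form on the universal cover, modulo an exact form, by one that is integrable and decays exponentially away from the support of its differential (§2). This is incompatible with a one-ended piece of the fundamental group (§3). Sections 4–6 are topological.

Several ideas have precedents. Elworthy, Li and Rosenberg [ELR] used (i) on universal covers to exclude pinched negative curvature. Ramachandran and Wolfson [RW] deduced virtual freeness from accessibility under a fill radius bound. Donaldson's theorem was applied to finite covers, for $\pi_1=\mathbb Z$, in [FHMT]; see also [Ka]. Section 5 adapts a method of Crisp [Cr], and §6 follows the approach of [HK, Hi].

Throughout, $X$ is the universal cover of $M$, $o\in X$ is a base point, and $\pi=\pi_1(M)$.

## 2. Decaying primitives

Assume (i) or (ii), and let $E=\Lambda^2$ or $E=\Lambda^+$ respectively. Then $\mathcal R\ge\kappa>0$ on $E$. In this section the constants $C,c>0$ depend only on the Riemannian manifold $M$.

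We first record a way to smooth Lipschitz functions. Choose $\chi\in C_c^\infty(X)$ with $\chi\geq 0$ and $\sum_{g\in\pi}\chi(g^{-1}x)=1$. If $b$ is 2-Lipschitz, then $\tilde b(x)=\sum_g\chi(g^{-1}x)\,b(go)$ is smooth and satisfies
$$|\tilde b-b|+|d\tilde b|+|\nabla^2\tilde b|\le C. \tag{2}$$

**Lemma 1.** *Let $\alpha$ be a smooth compactly supported one-form on $X$, and let $Q=\operatorname{supp}d\alpha$. There is a smooth function $h$ such that $\beta=\alpha-dh$ satisfies*

*(a) $|\beta(x)|\le C\|d\alpha\|_\infty\, e^{-c\,d(x,Q)}$ for all $x\in X$;*

*(b) $\sum_{g\in\pi}\sup_{B(go,\rho)}|\beta|<\infty$ for every $\rho>0$.*

*Proof.* If $d\alpha=0$, take $\beta=0$. Otherwise put $\eta=d\alpha$ in case (i), and $\eta=2d^+\alpha$ in case (ii). Since $\mathcal R$ is bounded and $\mathcal R\ge\kappa$, the Lax–Milgram theorem gives $\sigma\in W^{1,2}(X;E)$ with $\Delta\sigma=\eta$.

Interior elliptic estimates hold uniformly on $X$, because $M$ is compact. They show that $\sigma$ is smooth, lies in $W^{j,2}$ for every $j$, and satisfies
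$$|\sigma(x)|+|\nabla\sigma(x)|\le C\Big(\|\sigma\|_{L^1(B(x,1))}+\sup_{B(x,1)}|\eta|\Big). \tag{3}$$
In particular $\sigma\to0$ at infinity. Set $\beta=d^*\sigma$.

*Step 1: $\alpha-\beta$ is exact.* In case (i), $\Delta d\sigma=d\eta=0$. Integrating by parts against $d\sigma$ gives $d^*d\sigma=0$. Hence $d\beta=\Delta\sigma=d\alpha$.

In case (ii), $\Delta=2d^+d^*$ on self-dual forms. So $\theta=\alpha-\beta$ satisfies $d^+\theta=0$. Since $\theta$ is a $W^{1,2}$ limit of compactly supported forms, Stokes' theorem gives
$$\|d\theta\|_2^2=-\int_X d\theta\wedge d\theta=0.$$

In both cases $\alpha-\beta$ is closed. It is exact because $X$ is simply connected.

*Step 2: decay.* Let $u=|\sigma|$, and let $\Delta_0=d^*d$ on functions. By Kato's inequality,
$$(\Delta_0+\kappa)u\le|\eta| \tag{4}$$
weakly. Apply (2) to $b=d(\cdot,Q)$. For $c$ small,
$$(\Delta_0+\kappa)e^{-c\tilde b}\ge\tfrac\kappa2e^{-c\tilde b}.$$
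So, for $C$ large, $v=C\|\eta\|_\infty e^{-c\tilde b}$ satisfies $(\Delta_0+\kappa)v\ge|\eta|$.

For $\varepsilon>0$ the function $(u-v-\varepsilon)_+$ has compact support. Testing $(\Delta_0+\kappa)(u-v)\le0$ against it shows that it vanishes. Thus $u\le v$, and (3) gives (a).

*Step 3: integrability.* Test (4) against the compactly supported Lipschitz function
$$\varphi_\varepsilon=\min\{1,(u-\varepsilon)_+/\varepsilon\}.$$
Since $\langle du,d\varphi_\varepsilon\rangle\ge0$, we get $\kappa\int u\varphi_\varepsilon\le\int|\eta|$. Letting $\varepsilon\to0$ shows that $\sigma\in L^1$. The balls $B(go,\rho+1)$ have bounded overlap, and only finitely many of them meet $Q$. So (3) gives (b). ∎

## 3. Proof of Theorem B

By Dunwoody's theorem [Du], $\pi$ is the fundamental group of a finite graph of groups with finite edge groups, whose vertex groups are finite or one-ended. If all vertex groups are finite, then $\pi$ is virtually free [SW]. Suppose instead that some vertex group $V$ is one-ended.

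Because the edge groups are finite, $V$ is finitely generated and quasi-isometrically embedded in $\pi$. Indeed, in the associated tree of spaces, a path that leaves the vertex space of $V$ returns through the same edge space, and the edge spaces have bounded diameter.

Fix a finite generating set $\mathcal S$ of $V$ and a bi-infinite geodesic $(g_j)_{j\in\mathbb Z}$ in its Cayley graph, with $g_0=1$. Let $\gamma:\mathbb R\to X$ be the broken geodesic with $\gamma(j)=g_jo$. Constants may now depend on these choices. For some $\lambda>\max_{s\in\mathcal S}d(o,so)$ we have
$$\lambda^{-1}|t-t'|-C\le d(\gamma(t),\gamma(t'))\le\lambda|t-t'|.$$

*A wall across $\gamma$.* The function
$$b(x)=d\big(x,\gamma((-\infty,0])\big)-d\big(x,\gamma([0,\infty))\big)$$
is 2-Lipschitz, and $\pm b(\gamma(\pm t))\ge t/\lambda-C$ for $t\ge0$. Compose $\tilde b$ with a smooth function equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, and call the result $\psi$.

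Then $|d\psi|\le C$. Also $\psi(\gamma(t))=0$ for $t\ll0$, and $\psi(\gamma(t))=1$ for $t\gg0$. On $\Sigma=\operatorname{supp}d\psi$ we have $|b|\le C$, so
$$d(\gamma(t),\Sigma)\ge |t|/(2\lambda)-C. \tag{5}$$

*Cutting off the wall.* Choose $\phi_r\in C_c^\infty(X)$ with $\phi_r=1$ on $B(o,r)$ and $|d\phi_r|\le1$. Put $\alpha_r=\phi_r\,d\psi$. For large $r$,
$$\int_\gamma\alpha_r=1.$$
The form $d\alpha_r=d\phi_r\wedge d\psi$ is bounded independently of $r$ and is supported in $\Sigma\setminus B(o,r)$.

Write $\alpha_r=dh_r+\beta_r$ as in Lemma 1. By (a) and (5),
$$|\beta_r(\gamma(t))|\le Ce^{-c|t|/(2\lambda)}$$
uniformly in $r$. By (a) again, $\beta_r(\gamma(t))\to0$ as $r\to\infty$ for each fixed $t$. Dominated convergence gives $\int_\gamma|\beta_r|\to0$.

Fix a large $r$ for which this integral is less than $1/2$, and put $h=h_r$. The limits $h_\pm=\lim_{j\to\pm\infty}h(g_jo)$ exist, and
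$$h_+-h_-=\int_\gamma(\alpha_r-\beta_r)>\tfrac12 .$$

*A finite cut.* By (b), and because $\alpha_r$ has compact support,
$$\sum_{g\in V,\ s\in\mathcal S}|h(gso)-h(go)|<\infty .$$
This sum equals $\int_{\mathbb R}\nu(\tau)\,d\tau$, where $\nu(\tau)$ is the number of pairs $(g,s)$ for which exactly one of $h(go)$ and $h(gso)$ exceeds $\tau$. So $\nu(\tau)<\infty$ for some $\tau\in(h_-,h_+)$.

For this $\tau$, the set $\{g\in V:h(go)>\tau\}$ has finite edge boundary in the Cayley graph. It contains $g_j$ for $j\gg0$, and its complement contains $g_j$ for $j\ll0$. Thus $V$ has at least two ends, a contradiction. ∎

## 4. The intersection form of the universal cover

From now on $M$ is as in Theorem A. By Theorem B and the Bochner formula on $\Lambda^+$,
$$\pi\text{ is virtually free, and every finite cover of }M\text{ has }b^+=0. \tag{6}$$
The rest of the proof uses only (6).

Suppose first that $\pi$ is finite. Then $\chi+\operatorname{sign}=2-2b_1+2b^+$ equals $2$ for both $M$ and $X$. This quantity is multiplicative under finite covers, so $\pi=1$. Theorem A then follows from the theorems of Donaldson and Freedman. **We assume from now on that $\pi$ is infinite.**

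Let $\Pi=H_2(X)=\pi_2(M)$. For $x,y\in\Pi$ put $\langle x,y\rangle=-x\cdot y$, the negative of the intersection number in $X$. This form is symmetric and $\pi$-invariant. For fixed $x$ and $y$, we have $\langle x,gy\rangle=0$ for all but finitely many $g$.

**Proposition 2.** *The $\mathbb Z\pi$-module $\Pi$ is free. It has a basis $u_1,\dots,u_k$ such that the elements $gu_i$, for $g\in\pi$ and $1\le i\le k$, are orthonormal.*

*Proof.* Fix a free normal subgroup $F\subset\pi$ of finite index.

*Step 1: structure over $\mathbb ZF$.* This step is standard. The ring $\mathbb ZF$ has global dimension $2$, its finitely generated projective modules are free [Ba], and the module $\mathbb Z$ has projective dimension $1$.

Let $C_*$ be the cellular chain complex of $X$. Since $H_1(X)=0$, the cycle modules $Z_1\subset C_1$ and $Z_2\subset C_2$ are direct summands over $\mathbb ZF$. Hence $\Pi$ is finitely generated, and
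$$H^2(X/F;\mathbb ZF)=\operatorname{Hom}_{\mathbb ZF}(\Pi,\mathbb ZF)=\ker(Z_2^*\to C_3^*).$$
This kernel is projective, by the bound on the global dimension. Poincaré duality now shows that $\Pi$ is free over $\mathbb ZF$ and that its equivariant intersection form is nonsingular.

Choose a $\mathbb ZF$-basis $e_1,\dots,e_l$ of $\Pi$. Nonsingularity gives $e_i^*\in\Pi$ with $\langle e_i^*,ge_j\rangle=\delta_{ij}\delta_{g,1}$ for $g\in F$. Put
$$D=\max_i\sum_{j}\sum_{g\in F}|\langle e_i^*,ge_j^*\rangle|<\infty.$$

*Step 2: a uniform bound in finite covers.* Let $K$ be a normal subgroup of finite index in $F$. Since $K$ is free, the spectral sequence of the covering identifies $H_2(X/K)$ with the coinvariants $\Pi_K$. The negative of its intersection form is
$$\langle\bar x,\bar y\rangle_K=\sum_{g\in K}\langle x,gy\rangle. \tag{7}$$
By (6) this form is positive definite.

Given $0\neq x\in\Pi$, residual finiteness of $F$ provides $K$ with $\bar x\ne0$ and $\langle\bar x,\bar x\rangle_K=\langle x,x\rangle$. So $\langle\cdot,\cdot\rangle$ is positive definite on $\Pi$ as well.

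For any $K$, the images of the $ge_i$, with $g\in F/K$, form a $\mathbb Z$-basis of $\Pi_K$. The images of the $ge_i^*$ form the dual basis. The Gram matrix of the dual basis is symmetric with absolute row sums at most $D$, so its norm is at most $D$. It is the inverse of the Gram matrix of the original basis. Hence the coordinates $v_a$ of any $v\in\Pi_K$ in the original basis satisfy
$$\sum_a v_a^2\le D\,\langle v,v\rangle_K. \tag{8}$$

*Step 3: unit vectors lift.* Let $\mathcal G$ be the graph with vertices $ge_i$, for $g\in F$, in which distinct vertices are adjacent when they are not orthogonal. It is locally finite, and $F$ acts freely on it with finitely many orbits. By residual finiteness, choose $K$ so that every nontrivial element of $K$ moves every vertex a distance greater than $D$.

Let $v\in\Pi_K$ satisfy $\langle v,v\rangle_K=1$. By (8), its support has at most $D$ vertices. The support is connected in $\mathcal G/K$. Otherwise $v$ would be the sum of two nonzero orthogonal lattice vectors, and $\langle v,v\rangle_K\ge2$.

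Lift a spanning tree of the support to $\mathcal G$. This gives a lift $\tilde v\in\Pi$ whose support has diameter at most $D-1$. By the choice of $K$, we have $\langle\tilde v,g\tilde v\rangle=0$ for $1\ne g\in K$. So (7) gives $\langle\tilde v,\tilde v\rangle=1$.

Donaldson's theorem [Do] says that a definite intersection form of a closed oriented smooth four-manifold is diagonalizable over $\mathbb Z$, whatever the fundamental group. So $\Pi_K$ is generated by unit vectors. If $U$ denotes the set of unit vectors of $\Pi$, it follows that $\operatorname{span}U$ maps onto $\Pi_K$.

By Cauchy–Schwarz, two elements of $U$ are orthogonal unless they agree up to sign. By Bessel's inequality, each $x\in\Pi$ is orthogonal to all but finitely many of them. Therefore
$$\Pi=\operatorname{span}U\oplus U^\perp$$
as $\mathbb Z\pi$-modules. The summand $U^\perp$ is finitely generated and projective over $\mathbb ZF$, hence free. Its $K$-coinvariants vanish, so $U^\perp=0$.

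*Step 4: $\pi$ acts freely on $U/\pm1$.* The stabilizers are finite. So suppose that $gu=\pm u$, where $u\in U$ and $g$ has prime order $p$.

If $p=2$, represent $u$ by an immersed sphere $S$ whose image in $X/\langle g\rangle$ is in general position. Then $g$ acts freely on the intersection points of $S$ and $gS$, and it preserves their signs. So $\langle u,gu\rangle$ is even, whereas it equals $\pm1$.

Now let $p$ be odd. The torsion-free group $F$ acts freely on $U/\pm1$, so $H_2(X/F)=\Pi_F$ has a basis indexed by the $F$-orbits. The element $g$ permutes this basis up to sign. Since $p$ is odd, each orbit of $g$ contributes one dimension to the $g$-invariant part of $H_2(X/F;\mathbb Q)$. The orbit of the image of $u$ has size one. Hence
$$p\;b_2\big((X/F)/\langle g\rangle\big)>b_2(X/F).$$
But $g$ acts freely on $X/F$. By (6), $b_2=-\operatorname{sign}$ for finite covers of $M$, so $b_2$ is multiplicative. This is a contradiction.

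Representatives of the $\pi$-orbits in $U/\pm1$ now give the required basis. Their number is $b_2(X/F)/[\pi:F]=b_2(M)$. ∎

## 5. The fundamental group

Attach 3-cells to $M$ along $u_1,\dots,u_k$, and call the resulting four-dimensional complex $N$. By Proposition 2, its universal cover $\tilde N$ is 2-connected, with $H_3(\tilde N)=H_3(X)$ and $H_4(\tilde N)=0$.

Let $\Omega$ be the space of ends of $X$. For a closed subset $S\subset\Omega$, let $\mathcal F(S)$ be the group of locally constant functions $S\to\mathbb Z$. By Poincaré duality there are isomorphisms of $\mathbb Z\pi$-modules
$$H_3(X)\cong H^1_c(X)\cong\mathcal E:=\mathcal F(\Omega)/\mathbb Z .$$
So the cellular chain complex of $\tilde N$ gives exact sequences of $\mathbb Z\pi$-modules
$$0\to Z_3\to C_3\to C_2\to C_1\to C_0\to\mathbb Z\to0,\qquad 0\to C_4\to Z_3\to\mathcal E\to0,$$
in which all $C_j$ are free. For a finite subgroup $G\subset\pi$, dimension shifting in Tate homology [Bro] yields
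$$\hat H_{i+4}(G)\cong\hat H_i(G;\mathcal E)\qquad(i\in\mathbb Z). \tag{9}$$
Omitted coefficients are $\mathbb Z$. These isomorphisms commute with the action of the normalizer of $G$.

Let $S_G\subset\Omega$ be the closed set of ends with nontrivial stabilizer in $G$. The restriction map $\mathcal F(\Omega)\to\mathcal F(S_G)$ is onto. Its kernel consists of the compactly supported locally constant functions on $\Omega\setminus S_G$. The group $G$ acts freely on this set, which is a countable union of compact open sets, so there is an open and closed fundamental domain. The kernel is therefore an induced module, and its Tate homology vanishes.

Combining this with (9) and the sequence $0\to\mathbb Z\to\mathcal F(\Omega)\to\mathcal E\to0$ gives an exact sequence
$$H_4(G;\mathcal F(S_G))\to H_8(G)\to H_3(G)\to H_3(G;\mathcal F(S_G))\to H_7(G)\to H_2(G). \tag{10}$$

**Lemma 3.** *Every nontrivial finite subgroup $G\subset\pi$ fixes exactly two ends.*

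*Proof.* If $G$ is cyclic, (10) gives
$$|H_3(G;\mathcal F(S_G))|=|G|^2. \tag{11}$$
If $G$ has prime order $p$, it acts trivially on $S_G$, and the group in (11) is $\mathcal F(S_G)\otimes\mathbb Z/p$. So $|S_G|=2$, which proves this case.

It follows that for any nontrivial finite $G$, the set $S_G$ is finite and $G$ fixes at most two ends. By Shapiro's lemma, $H_i(G;\mathcal F(S_G))=\bigoplus H_i(G_\xi)$, with one stabilizer $G_\xi$ for each orbit in $S_G$.

Let $G$ be a counterexample of least order. Each nontrivial proper subgroup $L$ fixes a pair of ends $\operatorname{Fix}(L)$, and all nontrivial subgroups of $L$ have the same pair. Distinct maximal subgroups intersect trivially. Otherwise they would have the same pair, and together they generate $G$.

Some maximal subgroup is normal. If not, then $G$ is not cyclic, so every element lies in a maximal subgroup. Each maximal subgroup $L$ is then its own normalizer, so its conjugates contain exactly $|G|-[G:L]$ nonidentity elements. This number is at least $|G|/2$ and less than $|G|-1$. So one conjugacy class of maximal subgroups covers too few elements, and two cover too many.

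Let $L$ be a normal maximal subgroup. It is nontrivial, since $|G|$ is not prime. The group $G$ preserves $\operatorname{Fix}(L)$ without fixing it pointwise. Hence $[G:L]=2$, and every element of $G\setminus L$ interchanges these two ends.

Suppose that $G\setminus L$ contains no involution. Then all elements of prime order lie in $L$, so $S_G=\operatorname{Fix}(L)$. An element $g\in G\setminus L$ fixes no end, because $1\ne g^2\in L$. By minimality $G=\langle g\rangle$. Now (11) reads $|L|=|G|^2$, which is absurd.

So there is an involution $t\in G\setminus L$. Either $t$ centralizes $L$, or it inverts some element $x^{-1}txt\ne1$ with $x\in L$. In both cases $t$ normalizes a subgroup $P\subset L$ of prime order $p$. The group $P\rtimes\langle t\rangle$ fixes no end, so it equals $G$. There are two cases.

* Suppose $p$ is odd. The involution acts on $P$ by $\pm1$, hence on $H_{2j-1}(P)$ by $(\pm1)^j$. So the $p$-primary parts of $H_3(G)$ and $H_7(G)$ have order $p$, and those of $H_2(G)$ and $H_8(G)$ vanish. By (10), the $p$-primary part of $\bigoplus H_3(G_\xi)$ has order $p^2$. But only the orbit $\operatorname{Fix}(P)$ contributes to it, and its contribution has order $p$.

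* Suppose $p=2$. Then $G=(\mathbb Z/2)^2$, and all the stabilizers $G_\xi$ have order two. So $H_4(G;\mathcal F(S_G))=0$. By (10), $H_8(G)=(\mathbb Z/2)^4$ injects into $H_3(G)=(\mathbb Z/2)^3$.

Both cases are impossible. ∎

Thus for $G\ne1$ the set $S_G$ consists of two fixed points, and $\mathcal F(S_G)/\mathbb Z\cong\mathbb Z$. So (9) becomes $\hat H_{i+4}(G)\cong\hat H_i(G)$. Taking $i=-2,-1,0$ gives
$$H_2(G)=0,\qquad H_3(G)\cong\mathbb Z/|G|,\qquad H_4(G)=0. \tag{12}$$
In particular the cohomological period of $G$ divides $4$ [Bro, VI.9]. An element that normalizes $G$ and fixes both ends acts trivially on $\hat H_{-1}(G;\mathcal F(S_G)/\mathbb Z)=\mathbb Z/|G|$. It therefore acts trivially on $H_3(G)$.

**Proposition 4.** *We have $\pi=\Gamma_1*\cdots*\Gamma_m$ with $\Gamma_i=G_i\rtimes_{\theta_i}\mathbb Z$. Each $G_i$ is finite and satisfies (12), and $\theta_i$ acts trivially on $H_3(G_i)$.*

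*Proof.* Being finitely generated and virtually free, $\pi$ acts without inversions on a tree $T$, with finite stabilizers and finite quotient [SW]. Choose $T$ with the fewest edge orbits. It is locally finite, and its space of ends is equivariantly identified with $\Omega$.

For a nontrivial finite subgroup $G$, let $\ell(G)$ be the line in $T$ joining its two fixed ends. We call such a line an *axis*. The group $G$ fixes $\ell(G)$ pointwise, and its nontrivial subgroups have the same axis. If two axes share a vertex $v$, both equal $\ell(\pi_v)$. So distinct axes are disjoint.

We claim that every vertex $v$ with $\pi_v\ne1$ lies on $\ell(\pi_v)$. If not, let $e=[v,w]$ be the first edge from $v$ towards that axis. Then $\pi_v=\pi_e\subset\pi_w$. The vertices $v$ and $w$ have different distances from their common axis, so they lie in different orbits. Collapsing the orbit of $e$ merges their vertex groups into the finite group $\pi_v*_{\pi_e}\pi_w=\pi_w$. This contradicts the choice of $T$.

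It follows that every edge with nontrivial stabilizer lies on an axis. Collapse each axis to a point. The resulting tree has trivial edge stabilizers. So $\pi$ is the free product of a finitely generated free group and finitely many stabilizers of axes.

Let $\Gamma$ be the stabilizer of an axis $\ell$. It acts cocompactly on $\ell$, because any element taking a vertex of $\ell$ into $\ell$ preserves $\ell$. No element reflects $\ell$: it would fix a vertex $v\in\ell$, and $\pi_v$ fixes $\ell$ pointwise. Therefore $\Gamma=G\rtimes\mathbb Z$, where $G$ is the pointwise stabilizer of $\ell$. The generator of $\mathbb Z$ fixes both ends of $\ell$, so it acts trivially on $H_3(G)$.

The infinite cyclic free factors are the case $G=1$. The number of factors is $b_1(\pi)=m$. ∎

This proves part 1 of Theorem A.

## 6. The homotopy type

We use two published results.

* **Swan and Wall** ([Sw], [Wa, §4]). Let $G$ be finite with $H_3(G)\cong\mathbb Z/|G|$, and let $c$ generate $H_3(G)$. There is a homotopy space form $Y$ with fundamental group $G$ whose fundamental class maps to $c$. Every automorphism of $G$ fixing $c$ is induced by an orientation-preserving self-equivalence of $Y$.

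* **Baues and Bleile** ([BB], extending [HK]). Let $B$ be a space with $\pi_j(B)=0$ for $j\ge3$. Suppose that two oriented four-dimensional Poincaré complexes have 3-connected maps to $B$ carrying their fundamental classes to the same element of $H_4(B)$. Then there is an orientation-preserving homotopy equivalence between them.

### Construction of the model

Let $c\in H_4(\pi)=\bigoplus H_4(\Gamma_i)$ be the image of $[M]$. By Proposition 4, the Wang sequence gives isomorphisms
$$H_4(\Gamma_i)\xrightarrow{\ \cong\ }H_3(G_i)\xrightarrow{\ \cong\ }H_3(\Gamma_i).$$
Their composite is, up to sign, cap product with a generator $\tau_i$ of $H^1(\Gamma_i)$. Let $c_i\in H_3(G_i)$ correspond to the $i$-th component of $c$.

We claim that $c_i$ generates $H_3(G_i)$. The map $H_3(N)\to H_3(\pi)$ is onto, because $\pi_2(N)=0$. The images of the $u_j$ in $H_2(M)$ have intersection matrix $-I$, so they are linearly independent. Hence $H_3(M)\to H_3(N)$ is also onto. By Poincaré duality in $M$, the classes $\tau_i\cap c=\pm c_i$ therefore generate $H_3(\pi)=\bigoplus H_3(G_i)$. This proves the claim.

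Let $Y_i$ be the homotopy space form associated with $(G_i,c_i)$. Let $N_i$ be the mapping torus of an orientation-preserving self-equivalence inducing $\theta_i$. This is a four-dimensional Poincaré complex with $\pi_1(N_i)=\Gamma_i$ and $\pi_2(N_i)=0$. By naturality of the Wang sequence, we may orient it so that $[N_i]$ maps to the $i$-th component of $c$. Put
$$M'=N_1\#\cdots\#N_m\ \#\ k\,\overline{\mathbb{CP}}^2 .$$
Then $\pi_1(M')=\pi$, and $[M']$ maps to $c$. The module $\pi_2(M')$ is free on the $k$ projective lines. Sending these to $u_1,\dots,u_k$ identifies $\pi_2(M')$ with $\Pi$ and preserves the equivariant intersection forms.

### Proof of part 2

The first $k$-invariants of $M$ and $M'$ lie in
$$H^3(\pi;\Pi)\cong H^3(F;\mathbb ZF)^k=0.$$
So there are 3-connected maps $f:M\to B$ and $f':M'\to B$ to a common second Postnikov stage $B$, compatible with our identifications. It suffices to show that
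$$z=f_*[M]-f'_*[M']\in H_4(B)$$
vanishes.

The universal cover of $B$ is $K(\Pi,2)$. Its odd homology vanishes, and its fourth homology is the group $\operatorname{Sym}\subset\Pi\otimes_{\mathbb Z}\Pi$ of symmetric tensors. Since $\Pi$ is free over $\mathbb Z\pi$, we have $H_2(\pi;\Pi)=0$. The spectral sequence of the covering therefore gives an exact sequence
$$\operatorname{Sym}_\pi\to H_4(B)\to H_4(\pi).$$
Both fundamental classes map to $c$, so $z$ is the image of some $\zeta\in\operatorname{Sym}_\pi$.

Since $H^2(\pi;\Pi)=H^3(\pi;\Pi)=0$, we have $H^2(B;\Pi)=\operatorname{Hom}_{\mathbb Z\pi}(\Pi,\Pi)$. Let $\iota$ be the class corresponding to the identity. Evaluating $\iota\cup\iota$ defines a homomorphism
$$q:H_4(B)\to(\Pi\otimes\Pi)_\pi .$$
By Poincaré duality, $q(f_*[M])$ and $q(f'_*[M'])$ are determined by the equivariant intersection forms. Both equal $-\sum_j[u_j\otimes u_j]$. So $q(z)=0$.

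The composite $\operatorname{Sym}_\pi\to H_4(B)\to(\Pi\otimes\Pi)_\pi$ is induced by the inclusion of $\operatorname{Sym}$. We check that it is injective. The module $\operatorname{Sym}$ has a $\mathbb Z$-basis permuted by $\pi$, consisting of the tensors $a\otimes a$ and $a\otimes b+b\otimes a$, where $a\neq b$ range over $\{gu_j\}$. Similarly, $\Pi\otimes\Pi$ has the permuted basis of ordered pairs. The two groups of coinvariants are free abelian on the respective orbits. Distinct orbits of unordered pairs map to nonzero elements with disjoint supports, which gives injectivity.

Hence $\zeta=0$, and so $z=0$. This proves part 2.

### Proof of part 3

If $\pi$ is torsion-free, then every $G_i$ is trivial. So $\pi$ is free of rank $m$, each $N_i$ is homotopy equivalent to $S^1\times S^3$, and $M\simeq X_{m,k}$.

By Proposition 2, $M$ and $X_{m,k}$ have isometric equivariant intersection forms. Both are smooth, so their Kirby–Siebenmann invariants vanish. They also have the same $w_2$-type: both are spin if $k=0$, and both have non-spin universal cover if $k>0$.

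For free fundamental groups, these invariants determine a closed oriented four-manifold up to topological $s$-cobordism [HKT, Theorem C]. For $\pi=1$ or $\mathbb Z$ they determine it up to homeomorphism [FQ, §§10.1, 10.7]. This completes the proof of Theorem A. ∎

## 7. Proof of the Corollary

We use the modified scalar curvature of Gursky [Gu]. Let $w$ be the largest eigenvalue of $W^+$. It is a Lipschitz function, and $6w\le2\sqrt6\,|W^+|$ because $W^+$ is trace-free. Put $\mathcal L=6\Delta_0+R-6w$. By the definition of $Y[g]$ and Hölder's inequality,
$$\int_M u\,\mathcal Lu\ \ge\ \big(Y[g]-2\sqrt6\,\|W^+\|_{L^2}\big)\,\|u\|_{L^4}^2 .$$
So the lowest eigenvalue of $\mathcal L$ is positive. Its positive eigenfunction is of class $C^2$. Approximating it in $C^2$ gives a smooth $u>0$ with $\mathcal Lu>0$.

For the metric $u^2g$, the function $R-6w$ equals $u^{-3}\mathcal Lu>0$. This is condition (1), so Theorem A applies. ∎
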